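\documentclass[10pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\pa{\partial}
\newcommand\ep{\varepsilon}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\vp{\varpi}
\newcommand\vt{\vartheta}
\newcommand\om{\omega}
\newcommand\la{\lambda}
\newcommand\de{\delta}
\newcommand\De{\Delta}
\newcommand\ka{\kappa}
\newcommand\si{\sigma}
\newcommand\Th{\Theta}
\newcommand\Om{\Omega}
\newcommand\U{\mathcal U}
\newcommand\D{\mathcal D}
\newcommand\Hy{\mathrm H}
\newcommand\ls{\lesssim}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator\sech{sech}

\title{Stable blowup at the tip\\ of an angle-crested water wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

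\begin{document}
\maketitle

\begin{abstract}
We show that an acute corner of a two-dimensional water drop can open up to a right angle in finite time while the rest of the drop stays regular. The velocity gradient blows up only at the tip, like $(T-t)^{-1/3}$, and at time $T$ it is comparable to $|\log r|^{1/2}$ at distance $r$ from the tip. This happens for an open set of data, starting from any acute angle, and for all data whose corner is opening and close enough to a right angle. No symmetry is assumed. The range of angles is sharp: a right or obtuse convex corner with nonzero velocity gradient admits no $C^1$ evolution.
\end{abstract}

\section{Introduction}

This paper concerns a drop of ideal irrotational fluid moving in the plane without surface tension. The drop occupies a bounded region $\Om(t)$, whose boundary $\Gamma(t)$ moves with the fluid, and the velocity and pressure satisfy
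\begin{equation}\label{WW}
\pa_tv+(v\cdot\nabla)v=-\nabla P,\quad \nabla\cdot v=\nabla^\perp\cdot v=0\quad\text{in }\Om(t),\qquad P=0\quad\text{on }\Gamma(t).
\end{equation}
Gravity has been removed by passing to a freely falling frame.

The local theory for large smooth water waves goes back to Wu~\cite{Wu97}. Kinsey and Wu~\cite{KW,Wu19} extended it to interfaces with angled crests, which Agrawal~\cite{Ag20} showed to be rigid. Corners whose angle changes were constructed by C\'ordoba, Enciso and Grubic~\cite{CEG21,CEG}. In~\cite{CEG} they prove local wellposedness for a drop with an acute corner $z_*$, and they find that the corner obeys a closed system of ODEs. Let $\Th$ be its opening, $\alpha$ the direction of its bisector, $b_1:=\frac{d\bar v}{dz}(z_*)$ and $\beta_*:=-b_1e^{2i\alpha}$. In these variables the system reads
\begin{equation}\label{ODE}
\dot\Th=2\sin\Th\,\Re\beta_*,\qquad \dot\beta_*=\beta_*^2\cos\Th+|\beta_*|^2\sin\Th\tan\Th,\qquad \dot\alpha=\cos\Th\,\Im\beta_*.
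\end{equation}
It has solutions that blow up at a finite time $T$, and the main theorem of~\cite{CEG} deduces that the corresponding water waves break down no later than $T$. The argument is by contradiction. It does not say when, where or how the breakdown occurs, and it leaves open whether any water wave survives until time $T$.

System~\eqref{ODE} also governs the exact flows in infinite wedges found by Longuet-Higgins~\cite{LH72,LH80}. These have infinite energy and blow up everywhere at once, and Liu and Pego~\cite{LP} point out that the relevance of this to finite-energy flows is unclear. Our first result shows that every blowup orbit of~\eqref{ODE} is realized by a drop, in a stable way, and it describes the singularity. The precise statement is Theorem~\ref{T.precise}.

\begin{theorem}\label{T.1}
Take a drop with a corner of any angle in $(0,\frac\pi2)$, and any value of $b_1$ for which~\eqref{ODE} blows up, say at time $T$. There is an initial velocity with this value of $b_1$, and with H\"older continuous gradient, such that the solution of~\eqref{WW} exists exactly until time $T$. Up to and including that time, the interface does not self-intersect and the solution is regular away from the corner. At small distances $r$ from the corner,
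\begin{equation}\label{profile}
|\nabla v|\approx \min\big\{|\log r|^{1/2},\,(T-t)^{-1/3}\big\},\qquad -\pa_nP\approx r\min\big\{|\log r|^{2},\,(T-t)^{-4/3}\big\}.
\end{equation}
The same holds for all nearby data in a weighted Sobolev space.
\end{theorem}

Near the right angle the velocity does not have to be chosen at all.

\begin{theorem}\label{T.2}
The conclusions of Theorem~\ref{T.1} hold for every initial datum of size at most $M$ with $\Re\beta_*\ge 1/M$, provided that $\frac\pi2-\Th>0$ is small enough in terms of $M$.
\end{theorem}

An explicit example is the drop $\{r^{1/\mu}<\cos(\varphi/\mu),\ |\varphi|<\pi\mu/2\}$, in polar coordinates, with $v=(-x_1,x_2)$ and $\mu$ slightly below $\frac12$. Our last result shows that the restriction to acute corners is necessary.

\begin{theorem}\label{T.3}
Let $\Om(0)$ be a Lipschitz domain whose boundary near $z_*$ consists of two $C^1$ arcs meeting at an interior angle in $[\frac\pi2,\pi)$, and suppose that $\nabla v(z_*,0)\neq0$. Then there is no time interval on which~\eqref{WW} has a solution with $v$, $\nabla v$ and $P$ continuous up to the boundary.
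\end{theorem}

Some comments are needed. By~\eqref{profile}, $\|\nabla v\|_{L^\infty}$ belongs to $L^p(0,T)$ exactly when $p<3$. Thus the singularity forms even though $\int_0^T\|\nabla v\|_{L^\infty}dt$ and the arc-chord constant are finite. We do not claim that every datum whose corner orbit blows up survives until time $T$. Our data already have a corner, so we say nothing about singularities of smooth drops, and we do not treat periodic gravity waves. The existence proof is self-contained, while uniqueness is quoted from~\cite{CEG}.

The other singularities known for this problem are of a different nature. In a splash~\cite{CCFGG} the solution stays smooth, and in the scenario of Agrawal~\cite{Ag23} it is not controlled up to the singular time. Controlled singularities have recently been obtained for capillary waves, which can form a corner self-similarly~\cite{CCGGP}, and for collapsing cavities in three dimensions~\cite{LY}.

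The proof rests on a resonance. Near the corner the pressure has a forced part of size $r^2$ and a harmonic part of size $r^{\pi/\Th}$, and these merge as $\Th\to\frac\pi2$. In the variable $s\approx|\log r|$, the pressure therefore solves a first order equation whose memory extends over a length $(\frac\pi2-\Th)^{-1}$. Coupled to the local angle and strain, this equation obeys a comparison principle which keeps every finite scale behind the tip. The waves travelling along the interface are harmless because their frequency is integrable in time. Transferring the blowup of a scale-invariant flow to a corner, and reducing to a nonlocal model in $\log r$, are ideas that appear for other equations in the work of Elgindi and Jeong~\cite{EJ1,EJ2} and Elgindi~\cite{El}. The conformal formulation follows Wu~\cite{Wu97} and Dyachenko~\cite{Dy}, and the top order energy is modeled on that of Hunter, Ifrim and Tataru~\cite{HIT}.

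The paper is organized as follows. Section~\ref{S.prel} rewrites the problem on a strip. Section~\ref{S.apriori} contains the reduced system and the energy estimate, and Section~\ref{S.reg} constructs regularized solutions. Theorems~\ref{T.1} and~\ref{T.2} are proved in Section~\ref{S.sing}, and Theorem~\ref{T.3} in Section~\ref{S.obtuse}. The Appendix collects the facts we need about~\eqref{ODE}.

\section{Preliminaries}\label{S.prel}

\subsection{Definitions and notation}

We place the corner at rest at the origin. The map $w\mapsto\cosh w$ identifies the strip $\Sigma:=\{|\Im w|<\frac\pi2\}$, modulo $w\sim-w$, with a half-plane. We describe the drop by an even holomorphic function $Z(w,t)$ on $\Sigma$, which induces a conformal map onto $\Om(t)$ and tends to $0$ at both ends. The velocity is described by $F:=\bar v\circ Z$. Our unknowns are
\[
\ell:=\log Z=\rho+i\vt,\qquad q:=F/Z .
\]
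The function $g:=\ell_w$ is odd, and its only zero is a simple one at $w=0$. We write $f^\pm(s):=f(s\pm\frac{i\pi}2)$, abbreviate $f^+$ to $f$, and set $\check f(s):=f(-s)$. On the boundary we define
\[
\eta:=\bar F/Z=\bar qe^{-2i\vt},\qquad h:=\eta/g,\qquad j:=\Im h.
\]
Let $\U$ be the odd holomorphic function whose imaginary part is bounded and has trace $j$. Let $\Psi$ be an even holomorphic function whose real part is bounded and has trace $\frac12|F|^2$. For $\ka\ge0$ we consider
\begin{equation}\label{sys}
\ell_t=\U g+\ka\ell_{ww},\qquad q_t=\U q_w-\frac{\Psi_w}{Z^2g}+\ka q_{ww}.
\end{equation}
When $\ka=0$ this says that $Z_t=\U Z_w$ and $\pa_t\bar v=-d\Psi/dz$. The first identity is the kinematic condition, because $U:=h-\U$ is real on the boundary and $Z_t+UZ_s=\bar F$. The second one is the Euler equation with $P\circ Z=\Re\Psi-\frac12|F|^2$. So~\eqref{sys} with $\ka=0$ gives a solution of~\eqref{WW} as long as $Z$ traces a Jordan curve.

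On the boundary $\Psi_s=\bar FF_s+iA$, where $A$ is the inner normal derivative of $\Re\Psi-\frac12|F|^2$. With $D_t:=\pa_t+U\pa_s$ and $a:=A/|Z|^2$, system~\eqref{sys} becomes
\begin{equation}\label{bsys}
D_t\ell=\eta+\ka\ell_{ss},\qquad D_tq=-\frac{iae^{-2i\vt}}{g}-q\eta+\ka q_{ss},
\end{equation}
and $-\pa_nP=a|Z|/|g|$. We call the integral curves of $D_t$ \emph{trajectories}. The Poisson formula for the strip gives
\begin{equation}\label{A}
A(s)=\frac1{2\pi}\sum_\pm\int|F(s)-F^\pm(s-\si)|^2G_\pm(\si)\,d\si,\qquad G_+:=\frac1{4\sinh^2\frac\si2},\quad G_-:=\frac1{4\cosh^2\frac\si2}.
\end{equation}
Set $D:=-i\pa_s$, $\Pi:=\frac12(1+\tanh\frac{\pi D}2)$ and $\mathcal S:=D/\sinh\pi D$. Solving for $\U$ by Fourier transform gives $\Re\U_s=D\coth(\pi D)j+\mathcal S\check j$, that is,
\begin{equation}\label{Us}
U_s=2\Re\Pi h_s-\mathcal S(j+\check j).
\end{equation}
If $f$ is holomorphic and tempered on $\Sigma$, then $\widehat{f^-}=e^{\pi\xi}\widehat{f^+}$. Hence $\Pi$ is smoothing on such functions:
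\begin{equation}\label{hol}
\Pi f=\tfrac14\sech^2(\tfrac{\pi D}2)(f^++f^-),\qquad \Pi\bar f=\bar f-\overline{\Pi f}.
\end{equation}

The local opening and strain are measured, for $s\ge0$, by
\[
\mu:=-\Re g,\qquad \ep:=1-2\mu,\qquad \beta:=-qe^{2i\vt+i\pi\mu}.
\]
Their values at the corner $s=\infty$ are $\mu_*=\Th/\pi$, $\ep_*$ and $\beta_*$, and we write $b:=|\beta_*|$. The reflection $f(w)\mapsto\overline{f(\bar w)}$ preserves~\eqref{sys} and exchanges $s$ and $-s$. \emph{Every hypothesis or estimate stated for $s\ge0$ is understood to hold for the reflected solution as well.}

\subsection{Weighted Sobolev spaces}

Fix an integer $k\ge5$ and an even cutoff $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Set $\chi^s:=\chi(\cdot-s)$ and $|f|_r(s):=\|\chi^sf\|_{H^r}$. We write $f=O_r(\om)$ if $|f|_r\ls\om$. A positive weight $\om$ is \emph{$M$-slow} if
\[
\om(s')\le Me^{||s|-|s'||/100}\om(s)\qquad\text{for all } s,s'.
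\]
The kernels of $\Pi$, of $\mathcal S$, of the multiplier in~\eqref{hol} and of the Poisson integral are smooth away from the diagonal and decay at least like $e^{-|s|/2}$. So these operators preserve the bounds $O_r(\om)$ for slow weights and for the products of slow weights used below. We also have
\begin{equation}\label{comm}
[\Pi,c]f_s=O_0(\om_1\om_2)\qquad\text{if } c=O_2(\om_1),\ f=O_0(\om_2).
\end{equation}
After localizing, this follows from $|\Pi(\xi)-\Pi(\xi')||\xi'|\ls1+|\xi-\xi'|$.

Let $\Lambda(w):=\log(1+\cosh w)$ and $0<\nu\le\frac1{200}$. Our space of initial data $\D_\nu^k$ consists of the pairs
\[
\ell=c-\mu_*\Lambda+\tilde\ell,\qquad q=b_1+\tilde q,\qquad \tilde\ell=O_{k+1}(e^{-\nu|s|}),\quad \tilde q=O_{k+1/2}(e^{-\nu|s|}).
\]
Here $\tilde\ell,\tilde q$ are bounded, even and holomorphic, $0<\mu_*<\frac12$, $b_1\ne0$, $g$ does not vanish on the boundary, and $e^\ell$ traces a Jordan curve. The topology is that of $(c,\mu_*,b_1,\tilde\ell,\tilde q)$. Thus the tangent and the velocity gradient are H\"older continuous up to the corner, and each further derivative costs one power of the distance to it. A datum has \emph{size at most $M$} if $M$ bounds $|c|$, $|b_1|$, $1/\nu$, the norms of $\tilde\ell$ and $\tilde q$, $\sup_s|g|^{-1}$ and the arc-chord constant.

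\subsection{The pressure near a corner}

Only one part of the integral~\eqref{A} resonates. We split $a=V+R$, where
\[
V(s):=\frac1{2\pi|Z(s)|^2}\sum_\pm\int_0^\infty|F^\pm(s-\si)|^2e^{-\si}d\si .
\]
Then
\begin{equation}\label{Volt}
V_s+\ep V=W:=\frac{|F^+|^2+|F^-|^2}{2\pi|Z|^2},
\end{equation}
and $|Z|^2R=\mathcal Q(F,F)$ for a translation invariant Hermitian form $\mathcal Q$.

\begin{lemma}\label{L.Q}
For $r\ge2$ one has $|\mathcal Q(F_1,F_2)|_r(s)\ls\|F_1\|_{r,s}\|F_2\|_{r,s}$, where
\[
\|F\|_{r,s}:=\sup_{\pm,\si}\,e^{-\frac34\max(\si,0)-\frac14\max(-\si,0)}|F^\pm|_r(s-\si).
\]
\end{lemma}

\begin{proof}
The piece of~\eqref{A} with kernel $\chi G_+$ is a bilinear multiplier with symbol $p(\xi)+p(\xi')-p(\xi+\xi')$, where $p(\xi):=\frac1{2\pi}\int\chi G_+(1-\cos\xi\si)\,d\si$. Since $p$ is Lipschitz and $p(0)=0$, this symbol is $O(\min(|\xi|,|\xi'|))$. The piece therefore maps $H^r\times H^r$ to $H^r$. For the rest we use that $H^r$ is an algebra and integrate in $\si$. The integral converges because $G_\pm=e^{-|\si|}+O(e^{-2|\si|})$ at infinity, and $V$ removes the only term that grows.
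\end{proof}

Consider an exact wedge, $Z=Z_1e^{-\mu w}$ and $F=q_1Z$. By Lemma~\ref{L.Q}, $R=\mathfrak r(\mu)|q_1|^2$ with $\mathfrak r$ smooth on $[0,\frac35]$. If $\mu<\frac12$, then $\Re\Psi$ is a multiple of $\Re e^{-2\mu w}$, and we find
\begin{equation}\label{wedge}
V=\frac{|q_1|^2}{\pi\ep},\qquad a=\mu\tan(\pi\mu)|q_1|^2 .
\end{equation}
Accordingly, we write $V_*:=b^2/(\pi\ep_*)$.

\section{The a priori estimates}\label{S.apriori}

We measure the distance from an exact wedge by the local energy
\[
E(s,t):=\int(\chi^s)^2\Big[a\Big(\frac{|\pa_s^kg|^2}{|g|^2}+|g_s|^2+\vt_s^2\Big)+|q_s|^2\Big]ds'+\big\||D|^{1/2}(\chi^s\pa_s^kq)\big\|^2_{L^2}.
\]
Let $\fa,\fb,\vp$ be positive weights. We say that \emph{condition $\Hy(M)$} holds if they are $M$-slow, if $\fb^2\le M\fa$, $\vp\le M$ and $\vp(0)\ge1/M$, and if
\begin{equation}\label{H}
\tfrac1M\le|g|\le M,\quad |q|\le M\fb,\quad \tfrac1M\fa\le a\le M\fa,\quad E\le\fb^2\vp^2,\quad \tfrac1M\le\mu\le\tfrac35\ \text{ for }s\ge M.
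\end{equation}
In this section $(\ell,q)$ is a smooth solution of~\eqref{sys} satisfying $\Hy(M)$, and $\ka^2\le\fa$. The constants depend only on $M$ and $k$. In particular, they do not degenerate as $\mu\to\frac12$.

\subsection{The reduced system}

\begin{lemma}\label{L.red}
For $s\ge0$,
\begin{gather}
U_s=O_{k-1/2}(\fb),\qquad U+\check U=O(\fb),\qquad R=O(\fb^2),\qquad D_tR=O(\fa\fb),\label{r0}\\
V_s+\ep V=\tfrac1\pi|\beta|^2+O(\fb^2\vp),\label{rV}\\
(\pa_s+\ep)D_tV=O(\fa\fb),\qquad D_tV|_{s=0}=O(\fa\fb).\label{rVt0}
\end{gather}
For $s\ge M$ one has $R=\mathfrak r(\mu)|\beta|^2+O(\fb^2\vp)$ and
\begin{align}
D_t\ep&=-\tfrac4\pi\sin(\pi\mu)\Re\beta+O(\fb\vp),\label{re}\\
D_t\beta&=c(\ep)V+Q(\ep,\beta)+O(\sqrt\fa\,\fb\vp),\qquad c(\ep):=\frac{2e^{-i\pi\ep/2}}{1-\ep},\label{rb}\\
(\pa_s+\ep)D_tV&=\frac{4\sin\pi\mu}{\pi\mu}V\Re\beta+O(\sqrt\fa\,\fb^2+\fa\fb\vp).\label{rVt}
\end{align}
Here $Q:=\beta^2\cos\pi\mu+(i\sin\pi\mu+c(\ep)\mathfrak r(\mu))|\beta|^2$.
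\end{lemma}

By~\eqref{wedge}, equations~\eqref{re}--\eqref{rb} with no errors and with $V=|\beta|^2/(\pi\ep)$ are exactly the first two equations of~\eqref{ODE}.

\begin{proof}
Set $\vp_1:=\fb\vp/\sqrt\fa\ls\vp$, $u:=\pa_s^kg$ and $r:=\pa_s^kq$. By interpolation,~\eqref{H} gives
\begin{equation}\label{der}
\vt_s=O_k(\vp_1),\qquad g_s=O_{k-1}(\vp_1),\qquad q_s,\ \eta_s=O_{k-1/2}(\fb\vp).
\end{equation}

\emph{The transport.} We have $h_s=O_{k-1}(\fb\vp)$, and the kernel of $\mathcal S$ has integral $1/\pi$. So~\eqref{Us} yields
\begin{equation}\label{U1}
U_s=-\tfrac1\pi(j+\check j)+O_{k-1}(\fb\vp).
\end{equation}
Next, $\pa_s^{k+1}h=g^{-1}e^{-2i\vt}\bar r_s-\eta g^{-2}u_s+O_0(\fb\vp)$. By~\eqref{hol} and~\eqref{comm}, $\Pi$ keeps the first term and kills the second, up to $O_0(\fb\vp)$. Hence
\begin{equation}\label{U2}
\pa_s^{k+1}U=2\Re(g^{-1}e^{-2i\vt}\bar r_s)+O_0(\fb\vp),\qquad U_{ss}=O_{k-3/2}(\fb\vp).
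\end{equation}
Since $\U$ is odd, $\U+\check\U=\U^+-\U^-$. This is the integral of $\U_w=O(\fb)$ across the strip, so $U+\check U=O(\fb)$.

\emph{Comparison with a wedge.} Fix $s_1\ge0$ and let $w_1:=s_1+\frac{i\pi}2$. As $g$ is bounded on $\Sigma$, the bounds on $\mu$ imply
\[
\rho^\pm(s_1-\si)-\rho(s_1)\le C+\tfrac35\max(\si,0).
\]
Thus $\|F/Z(w_1)\|_{k+1/2,s_1}\ls\fb$, and near $s_1$ Lemma~\ref{L.Q} gives $R,W=O_{k+1/2}(\fb^2)$.

If $s_1\ge M$, let $\ell_1(w):=\ell(w_1)-\mu(s_1)(w-w_1)$ and $q_1:=q(w_1)$. By~\eqref{der} and the Poisson formula for $g_w$ and $q_w$,
\begin{equation}\label{osc}
|\ell^\pm-\ell_1^\pm|_{k+1}(s_1-\si)+\fb(s_1)^{-1}|q^\pm-q_1|_{k+1/2}(s_1-\si)\ls\vp(s_1)e^{|\si|/20}.
\end{equation}
Therefore $\|(F-q_1e^{\ell_1})/Z(w_1)\|_{k+1/2,s_1}\ls\fb\vp$. By Lemma~\ref{L.Q}, near $s_1$ the functions $R$ and $W$ differ by $O_{k+1/2}(\fb^2\vp)$ from the constants $\mathfrak r(\mu(s_1))|q_1|^2$ and $|q_1|^2/\pi$. For $s_1\le M$ we have $\vp\approx1$. So in all cases~\eqref{rV} holds and $R_s,W_s=O_{k-1/2}(\fb^2\vp)$. Also $V=a-R=O(\fa)$. The derivative of~\eqref{Volt} is a linear ODE for $V_s$, and solving it from $s_1$ gives
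\begin{equation}\label{as}
|a_s|_{k-1/2}\ls|V_s|+\sqrt\fa\,\fb\vp\ls\fa .
\end{equation}

\emph{The equations for $\ep$ and $\beta$.} For $s\ge M$, \eqref{osc} shows that $\pm g(\pm s)=-\mu+O(\vp)$ and $\eta(\pm s)=-\bar\beta e^{\pm i\pi\mu}+O(\fb\vp)$, with $\mu,\beta$ evaluated at $s$. Hence
\begin{equation}\label{jj}
j+\check j=\frac{2\sin\pi\mu}{\mu}\Re\beta+O(\fb\vp).
\end{equation}
From $D_tg=\eta_s-U_sg+\ka g_{ss}$ and~\eqref{U1} we get $D_t\ep=-\frac{2\mu}\pi(j+\check j)+O(\fb\vp)$ for all $s\ge0$. This gives~\eqref{re}. Now differentiate the definition of $\beta$, using~\eqref{bsys}, \eqref{re} and $1/g=-1/\mu+O(\vp_1)$. The result is
\[
D_t\beta=\beta^2\cos\pi\mu+i|\beta|^2\sin\pi\mu-ie^{i\pi\mu}a/\mu+O(\sqrt\fa\,\fb\vp),
\]
which is~\eqref{rb}.

\emph{The time derivative of the pressure.} By translation invariance, $D_tR(s_1)$ is obtained by applying $\pa_t+U(s_1)\pa_w$ to the arguments of $\mathcal Q(F,F)/|Z|^2$. Use~\eqref{bsys}, \eqref{as} and the bounds for $U_s$ and $U+\check U$. At $s_1-\si$, on either line, this vector field maps $\ell$ to $O_2(\fb e^{|\si|/20})$ and $q$ to $O_2(\fa e^{|\si|/20})$. Lemma~\ref{L.Q} gives $D_tR=O(\fa\fb)$. The same argument applies to $V$ at $s=0$, where the integrand decays like $e^{-\si/2}$.

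Finally, \eqref{bsys} gives $D_t|q|^2=2aj+O(\sqrt\fa\,\fb^2)$. Both $a$ and $\check A/|Z|^2$ equal $V+O(\fb^2)$, because $|Z|^2V$ is invariant under the reflection. Thus $D_tW=\frac1\pi(j+\check j)V+O(\sqrt\fa\,\fb^2)$. Applying $D_t$ to~\eqref{Volt} we obtain
\[
(\pa_s+\ep)D_tV=D_tW-VD_t\ep+U_sV_s=\tfrac{1+2\mu+\ep}\pi(j+\check j)V+O(\sqrt\fa\,\fb^2+\fa\fb\vp).
\]
Since $1+2\mu+\ep=2$, this proves~\eqref{rVt0} and, by~\eqref{jj}, also~\eqref{rVt}.
\end{proof}

\subsection{The basic energy estimate}

\begin{lemma}\label{L.en}
Let $\gamma(s)$ be the supremum of $\max(D_t\log a,0)$ over $[s-2,s+2]$. For $s\ge0$,
\[
D_tE\le\gamma E+C\fb\vp\big(\sqrt\fa\,\fb\vp+|V_s|\big).
\]
\end{lemma}

\begin{proof}
Put $\mathfrak f:=\sqrt\fa\,\fb\vp+|V_s|$. Differentiate $k$ times the equations for $g$ and $q$, using~\eqref{der}, \eqref{U2} and~\eqref{as}. In the first one the terms with $\bar r_s$ cancel, and we are left with
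\[
D_tu=-\frac g{\bar g}e^{2i\vt}r_s+\ka u_{ss}+O_0(\fb\vp),\qquad D_tr=\frac{iae^{-2i\vt}}{g^2}u+\ka r_{ss}+O_{1/2}(\mathfrak f).
\]
Likewise $D_t\vt_s,\ D_tg_s=O(\fb\vp)$ and $D_tq_s=O(\mathfrak f)$, which takes care of the lower order part of $E$. The remainders in the displayed equations contribute $O(\fb\vp\,\mathfrak f)$, and the derivative of $a$ contributes at most $\gamma E$.

The cutoff moves with speed $U(s)$, and $U-U(s)=O_2(\fb)$ near its support. For $f=\chi^sr$ and a localization $\tilde U$ of $U-U(s)$, the standard commutator bound
\[
\big|\Re\langle|D|f,\tilde Uf_s\rangle\big|\ls\|\tilde U\|_{H^2}\|f\|^2_{H^{1/2}}
\]
applies. So the transport terms contribute $O(\fb^3\vp^2)$, and $D_t|g|^{-2}$ does too. After integrating by parts and discarding the negative terms, the viscosity contributes at most $C\ka\fb^2\vp^2$.

It remains to consider the two leading terms. The symbol of $|D|+D-2D\Pi$ is bounded, so~\eqref{hol} and~\eqref{comm} give $|D|(\chi^sr)=i\chi^sr_s+O_{L^2}(\fb\vp)$. Up to $O(\sqrt\fa\,\fb^2\vp^2)$, the two terms are therefore $\mp2\Re\int(\chi^s)^2ae^{-2i\vt}g^{-2}u\bar r_s$, and they cancel.
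\end{proof}

\section{Regularization of the equations}\label{S.reg}

All estimates will be proved for $\ka>0$, uniformly in $\ka$, so we only need a parabolic existence result.

\begin{lemma}\label{L.loc}
Let $\ka>0$, and take a datum in $\D^k_\nu$ whose corner orbit is defined on $[0,T)$. Then~\eqref{sys} has a solution on some interval $[0,t_1)$, smooth for $t>0$. The functions $\ep,\beta,V,E$ are continuous on $[0,\infty]\times[0,t_1)$ and equal $\ep_*,\beta_*,V_*,0$ at $s=\infty$. If $t_1<T$ and $\Hy(M)$ holds on $[0,t_1)$ with $\fa,\fb\approx1$ and $\vp\ls(1+|s|)^{-3}$, the solution extends beyond $t_1$.
\end{lemma}

\begin{proof}
With the parameters given by~\eqref{ODE}, write $\ell=i\alpha-\mu_*\Lambda+f_1$ and $q=b_1+f_2$. Let $\om:=(1+|s|)^{-2}$. Let $X^r$ be the Banach space of bounded even holomorphic pairs with
\[
\Im f_1=O_0(\om),\qquad \pa_sf_1=O_r(\om),\qquad f_2=O_{r+1/2}(\om).
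\]
For $(f_1,f_2)\in X^r$, the function $j$ tends to $(\frac\pi2\dot\mu_*\mp\dot\alpha)/\mu_*$ as $s\to\pm\infty$, with error $O_r(\om)$. Hence $\U=(\dot\mu_*/\mu_*)w+\tilde\U$, with $\tilde\U$ bounded and $\tilde\U_s=O_{r-1}(\om)$. The system takes the form
\[
\pa_tf_i=\ka\pa_w^2f_i+\frac{\dot\mu_*}{\mu_*}w\pa_wf_i+\mathcal N_i,
\]
where
\[
\mathcal N_1=\dot\mu_*(\Lambda-w\Lambda')+\tilde\U g-i\dot\alpha-\ka\mu_*\Lambda'',\qquad \mathcal N_2=\tilde\U\pa_wf_2-\frac{\Psi_w}{Z^2g}-\dot b_1 .
\]
The trace of $\Psi_w/(Z^2g)$ is $hq_s+q\eta+iae^{-2i\vt}/g$. We compare $a$ with its value~\eqref{wedge} for the corner wedge. For $R$ we use Lemma~\ref{L.Q}. For $V$ we use its definition, in which the integrand is $O(e^{-\ep_*\si})$ because $\rho=-\mu_*|s|+O(1)$. This shows that $a$ minus its limit is $O_r(\om)$, with locally Lipschitz dependence on $(f_1,f_2)$. The limits of $\Im\mathcal N_1$ and $\mathcal N_2$ at $s=\pm\infty$ vanish by~\eqref{ODE}, which gives $\dot b_1=-|b_1|^2e^{-2i\alpha}/\cos\Th$. Bounds pass from the boundary to $\Sigma$ by the Phragm\'en--Lindel\"of principle. So for $r\ge k$ the map $\mathcal N:X^r\to X^{r-1}$ is locally Lipschitz on the open set where $\inf_s|g|>0$ and the only zero of $g$ is a simple one at $w=0$.

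The linear propagator from $t'$ to $t$ is convolution with a Gaussian of variance $\approx\ka(t-t')$, followed by the dilation $w\mapsto w\mu_*(t)/\mu_*(t')$. On the boundary, it amounts to a dilation and a convolution with that Gaussian shifted by $i\,O(t-t')$. The imaginary part of the shifted kernel has mean zero. Hence the propagator is bounded on $X^r$, and it gains $\theta$ derivatives at the cost of a factor $C_\ka(t-t')^{-\theta/2}$. Duhamel's formula and the contraction principle give a solution in $L^\infty_tX^k$, and iterating the gain gives smoothness. The continuity statement follows from local continuity and uniform decay.

Under the last hypothesis, integrating~\eqref{der} from infinity and using $\ell_t=\ka g_w$ at $w=0$ bounds the $X^k$ norm. The zeros of $g$ are controlled by the argument principle. So the construction can be restarted.
\end{proof}

\section{Finite-time singularity formation}\label{S.sing}

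Consider a datum in $\D_\nu^k$ whose corner orbit blows up at time $T$. We say that it has \emph{tip blowup} if~\eqref{WW} has a solution on $[0,T)$ with this datum and the following properties.
\begin{enumerate}
\item[(a)] The arc-chord constant is bounded on $[0,T)$. On compact sets of $s$, the functions $Z$ and $F$ are bounded in $H^{k+1}$ and $H^{k+1/2}$, uniformly in $t$. As $t\to T$, the interface converges to a Jordan curve with a right-angled corner.
\item[(b)] The corner obeys~\eqref{ODE}, and~\eqref{profile} holds for $0\le t\le T$ and all small $r$, with constants depending on the datum.
\item[(c)] It is the unique solution in the class of~\cite[Theorem 4.1]{CEG}, and its maximal time of existence is $T$.
\end{enumerate}

\begin{theorem}\label{T.precise}
\emph{(i)} Let $\ell_0$ describe any drop in $\D^k_{\nu_0}$, and let $b_1$ be such that~\eqref{ODE} blows up. There are $\nu\le\nu_0$ and a function $q_0$ with limit $b_1$ such that all data in a neighborhood of $(\ell_0,q_0)$ in $\D^k_\nu$ have tip blowup.

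\emph{(ii)} For every $M$ there is $\epsilon>0$ such that all data of size at most $M$ with $\Re\beta_*(0)\ge1/M$ and $\Th(0)>\frac\pi2-\epsilon$ have tip blowup.
\end{theorem}

\subsection{The final stage}

Take $M$ large. Suppose that at some time $t_0$ the number $\ep_0:=\ep_*(t_0)$ is small and
\begin{equation}\label{orb}
\Re\beta_*\ge b/M,\qquad b\ge1/M,\qquad K:=b^2\cot\Th\le M.
\end{equation}
By Lemma~\ref{L.ODE}, $K$ is constant and on $[t_0,T)$ one has
\[
\Re\beta_*\approx-\dot\ep_*\approx b\approx(K/\ep_*)^{1/2},\qquad \dot b\approx V_*,\qquad T-t_0\ls\int_{t_0}^Tb\,dt\ls\ep_0 .
\]
We use the weights
\[
m:=1+|s|,\quad y:=\ep_*m,\quad \om:=e^{-y/M},\quad L:=\min(m,1/\ep_*),\quad \fb^2:=1+KL,\quad \fa:=\fb^2L .
\]
Note that $L\approx m/(1+y)$, $\fb\ls b$ and $\fa\ls V_*$, and that $\fb\approx b$ when $y\ge1$. We write $\De\ep:=\ep-\ep_*$, and define $\De\beta$ and $\De V$ in the same way.

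\begin{proposition}\label{P.final}
Let $0<\ka\le1$. Suppose that at time $t_0$ condition $\Hy(M)$ holds with the weights $\fa$, $\fb$ and $\vp_0:=Mm^{-1/2}\om^2$, and that for $s\ge M$
\begin{equation}\label{init}
\begin{gathered}
\Re\beta\ge\fb/M,\qquad|\De\beta|\le Mb\om^2,\qquad|\De\ep|\le M\om^2/m,\\
\Re\De\beta\le b\vp_0,\qquad|\Im\De\beta|\le b\vp_0,\qquad\De\ep\ge-\vp_0/m .
\end{gathered}
\end{equation}
If $\ep_0$ is small enough in terms of $M$, the solution exists on $[t_0,T)$. It satisfies $\Hy(M')$ with $\vp:=C_2m^{-1/4}\om$, and $|\beta|\approx\fb$ for $s\ge S$. All the constants depend only on $M$ and $k$.
\end{proposition}

\begin{proof}
Fix $T_1<T$. We first replace $m$ by $\min(1+|s|,n)$, with $n\ep_*(T_1)$ large, so that the weights are positive at $s=\infty$. By Lemma~\ref{L.loc} we can then run a continuity argument on $[t_0,T_1]$. We assume $\Hy(M')$ and
\begin{equation}\label{boot}
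-C_1\om\le Y:=\De V/V_*\le\de\om,
\end{equation}
and we shall improve both. The bounds will not depend on $n$ or $T_1$. Letting $n\to\infty$ then verifies the continuation criterion of Lemma~\ref{L.loc}, which proves the proposition.

The constants are chosen in this order: $\de,C_1,C_2$; then $M'$; then a large $S$; and finally $\ep_0$. We denote by $C$ constants that depend only on $M$. Constants $C'$ may also depend on $\de,C_1,C_2,M'$, and constants $C''$ may depend on $S$ as well.

By~\eqref{r0}, $|U|\le C'b(1+|s|)$. So along a trajectory $m$ changes at most by a factor of $2$, and $-D_ty\approx bm$. Using also $\dot b\approx V_*\approx b^2/\ep_*$, we obtain along trajectories
\begin{equation}\label{int}
\int_{t_0}^tb\om\,dt'\le C\frac\om m,\qquad\int_{t_0}^tV_*\om\,dt'\le C\frac{b\om}{1+y}.
\end{equation}

\emph{Step 1: the region $|s|\le4S$.} Here the time derivatives of $g,q,a,V$ are bounded by $C''$, by~\eqref{bsys}, \eqref{r0} and~\eqref{rVt0}. As $T-t_0\ls\ep_0$, these functions stay arbitrarily close to their values at $t_0$. Hence the bounds on $g,q,a,\mu$ in~\eqref{H} hold with a constant $C$ and with room to spare. Also $V\le C\fa\le Cb^2m$, so $-1\le Y\le-\frac12$.

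\emph{Step 2: the angle and the strain for $s\ge S$.} Subtracting the corner equations from~\eqref{re}--\eqref{rb} gives
\[
D_t\De\beta=2\De V+\mathcal E_1,\qquad D_t\De\ep=-\tfrac4\pi\sin\Th\,\Re\De\beta+\mathcal E_2,
\]
where
\[
|\mathcal E_1|\le C'(\ep_*|\De V|+V_*|\De\ep|+b|\De\beta|+V_*\vp),\qquad|\mathcal E_2|\le C'b(|\De\ep|+\vp).
\]
Let $X_1$ and $X_2$ be the suprema of $|\De\beta|/(b\om)$ and $m|\De\ep|/\om$ along the past of a trajectory. By~\eqref{init}--\eqref{int},
\[
X_1\le C'(1+X_2/S+\ep_0X_1),\qquad X_2\le C'(1+X_1+X_2/S).
\]
So $X_1,X_2\le C'$. Therefore $|\mathcal E_1|\le\de V_*\om$ and $|\mathcal E_2|\le\de b\om$ if $S$ is large and $\ep_0$ is small. Integrating again, and using each side of~\eqref{boot} separately, we get
\begin{equation}\label{dev}
\begin{gathered}
\Re\De\beta,\ |\Im\De\beta|\le C\de\frac{b\om}{1+y},\qquad\De\ep\ge-C\de\frac\om m,\\
|\De\beta|\le CC_1\frac{b\om}{1+y},\qquad|\De\ep|\le CC_1\frac\om m .
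\end{gathered}
\end{equation}
Moreover, $\ep$ is small and $L$ is large in this region, and $V=a-R\ge\fa/2M'$. So~\eqref{rb} shows that $D_t\beta/V$ is close to $2$. Thus $\Re\beta$ increases along trajectories, and $|\beta|\le C\Re\beta\le Cb$.

\emph{Step 3: the comparison argument.} For $s\ge S$ and $y\le1$, \eqref{rV} and~\eqref{dev} give
\begin{equation}\label{Vup}
V_s\le\frac V{2m}+\frac{|\beta|^2}\pi+\fb^2 ,
\end{equation}
provided that $C\de\le\frac12$. With Step 1 this yields $V\le Cb^2m$. For $y\ge1$ we have $V\le2V_*$. So $V\le Cb^2L$ everywhere. By~\eqref{rV},
\[
Y_s+\ep_*Y=\ep_*f,\qquad f:=b^{-2}\big(|\beta|^2-b^2-\pi V\De\ep+O(C'\fb^2\vp)\big).
\]
Since $\Re\beta$ and $\Re\beta_*$ are positive, \eqref{dev} implies
\[
f\le\Big(\frac{C\de}{1+y}+\frac\de8\Big)\om,\qquad|f|\le\Big(\frac{CC_1}{1+y}+1\Big)\om .
\]
We integrate from $s=S$, where $-1\le Y\le-\frac12$. The weight $\om$ decays at most half as fast as the kernel $e^{-\ep_*s}$, so
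\[
-\Big(\frac{CC_1}{1+y}+4\Big)\om\le Y\le-\frac12e^{-\ep_*s}+\Big(\frac{C\de}{1+y}+\frac\de4\Big)\om .
\]
Choose $\de$ with $C\de\le\frac12e^{-4C}$. Treating the cases $1+y\ge4C$ and $1+y\le4C$ separately, we find $Y\le\frac\de2\om$. Next, $Y\ge-1\ge-\frac12C_1\om$ wherever $C_1\om\ge2$. At the other points $y\ge M\log(C_1/2)$, so the displayed lower bound gives $Y\ge-\frac12C_1\om$ if $C_1$ is large. This improves~\eqref{boot}. At $t=t_0$ the bounds~\eqref{dev} and $V\le Cb^2L$ hold by hypothesis, so the same argument shows that~\eqref{boot} holds initially.

\emph{Step 4: the size of $\beta$ and $a$ for $s\ge S$.} The constants in this step depend only on $M$ and $C_1$. We have $|D_t\beta|\le3V\ls b^2L$ and
\[
\int_{t_0}^tb^2L\,dt'\ls\int_{\ep_*}^\infty(K/x)^{1/2}\min(m,1/x)\,dx\ls(KL)^{1/2}.
\]
Hence $|\beta|\ls\fb$. Since $\fb$ is nondecreasing in $s$, \eqref{Vup} now gives $V\ls\fa$.

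By~\eqref{dev} there is $y_0\ge1$ such that $\Re\beta\gtrsim b$ whenever $y\ge y_0$. Let $t'\le t$ be the last time at which $y\ge y_0$ on the trajectory, or $t'=t_0$ if there is none. Then $\Re\beta(t)\ge\Re\beta(t')\gtrsim\fb(t')\gtrsim\fb(t)$. For $s\ge4S$ we integrate~\eqref{Volt} over $[s-L/2,s]$, where $\ep\ls1/L$ and $W\gtrsim\fb^2$. This gives $V\gtrsim\fa$.

Finally, $a=V+O(C'\fb^2)\approx\fa$ and $g=-\mu+O(C'\vp)$ is close to $-\frac12$. Together with Step 1, this improves all the bounds in $\Hy(M')$ except that for $E$, once $M'$ is large in terms of $M,C_1,C_2$.

\emph{Step 5: the energy.} For $s\ge S$, \eqref{rVt0} gives $|(\pa_s+\ep)D_tV|\le C'\fb L\,(\pa_s+\ep)V$. As $\fb L$ is nondecreasing in $s$, it follows that $|D_tV|\le C''\fb LV$. Hence $\gamma\le C''bL$. We also have $|V_s|\le C''\fb^2\om$. This follows from~\eqref{rV} if $y\le1$, and from $V_s=\ep_*V_*(f-Y)$ if $y\ge1$. Lemma~\ref{L.en} becomes
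\[
D_tE\le C''bLE+C''b\,\fb^2\om^2 .
\]
Along a trajectory, $\int_{t'}^tbL\le C\log(1+y(t')-y(t))$. Gronwall's inequality gives
\[
E\le C\fb^2m^{-1}\om(t_0)^4(1+y(t_0))^{C''}+C''\fb^2\om^2\min(\ep_0,1/m).
\]
The last term is at most $C''\ep_0^{1/2}\fb^2m^{-1/2}\om^2$. In the first one, $m^{-1/2}\om(t_0)^2(1+y(t_0))^{C''}\le2$ for small $\ep_0$, as one sees by separating the cases $m\le\ep_0^{-1/2}$ and $m\ge\ep_0^{-1/2}$. Thus $E\le C\fb^2m^{-1/2}\om^2$, and we take $C_2^2=4C$.
\end{proof}

\subsection{The initial stage}

To start from an arbitrary angle, we let each scale run through the corner orbit at its own speed. The tip is the fastest, and the body of the drop is almost at rest.

\begin{proposition}\label{P.first}
In the setting of Theorem~\ref{T.precise}(i), there is $M$ with the following property. For every small $\nu$ there is a function $q_0$ with limit $b_1$ such that, for all data near $(\ell_0,q_0)$ in $\D^k_\nu$ and all small $\ka$, the solution exists up to a time $t_0$ with $\ep_*(t_0)\approx\nu$. Its arc-chord constant is at most $M$ on $[0,t_0]$, and at $t_0$ it satisfies~\eqref{orb} and the hypotheses of Proposition~\ref{P.final}.
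\end{proposition}

\begin{proof}
Rescale time so that $T=1$. For $N$ large and $\nu\le N^{-2}$, set
\[
\psi(w):=\Big(1+\frac1N+\frac{w^2}{N^2}\Big)^{-3/4}\sech\nu w,\qquad\la:=1-\psi,\qquad q_0:=b_1\la,\qquad t_0:=1-(N\nu)^{3/2}.
\]
For real $s$, let
\[
d:=\frac N{N+|s|}+N\nu,\qquad\phi_0:=\Big(N^{-1/4}+\frac1{1+|s|}\Big)d\psi+\iota e^{-\nu\min(|s|,n)} .
\]
Then $\la\approx N^{-1}+\min(1,s^2/N^2)$, and the derivatives of $\la$ on $\overline\Sigma$ are $O(N^{-1/2}d\psi\la)$. As before, $n$ is sent to infinity at the end. The term with $\iota$ absorbs any sufficiently small perturbation of the datum in $\D^k_\nu$. If the corner parameters are perturbed, we compare with the perturbed orbit, for which the constants in Lemma~\ref{L.ODE} are uniform.

From now on $\psi,\la,d,\phi_0$ are evaluated at the initial point $s_0$ of each trajectory. Set $\tau:=1-\la t$, so that $\tau\ge\psi$ and $\tau^{2/3}\gtrsim d$ for $t\le t_0$. We define
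\begin{gather*}
\ep^\circ:=\ep_*(\la t),\qquad\beta^\circ:=\la\beta_*(\la t),\qquad b^\circ:=|\beta^\circ|,\qquad V^\circ:=\frac{(b^\circ)^2}{\pi\ep^\circ},\\
\fb:=\la\tau^{-1/3},\qquad\fa:=\la^2\tau^{-4/3},\qquad\phi:=C_2\phi_0\tau^{-5/3}e^{B(1-\tau^{1/3})},\qquad\vp:=\tau^{1/3}\phi .
\end{gather*}
The first four functions solve~\eqref{re}--\eqref{rb} with no error. By Lemma~\ref{L.ODE}, $\ep^\circ\approx\tau^{2/3}$, $b^\circ\approx\fb$ and $V^\circ\approx\fa$. The bootstrap assumptions are $\Hy(M')$, which includes $E\le\la^2\phi^2$, and
\begin{equation}\label{boot2}
|\beta-\beta^\circ|\le\phi b^\circ,\qquad|\ep-\ep^\circ|\le2\phi\ep^\circ\qquad\text{for }s_0\ge S .
\end{equation}
The constants are chosen in the order $C_2,M',B,S,N,\nu,\iota$. Now $C'$ may depend on $C_2$ and $M'$, and $C''$ also on $B$ and $S$. We write $o(1)$ for quantities that are small when $S$, and then $N$, are large.

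At $t=0$, formulas~\eqref{A} and~\eqref{Volt} give $a\approx\la^2$. So for $C_2$ and $M'$ large the assumptions hold initially, and the bounds on $E$ and in~\eqref{boot2} hold with an extra factor $\frac12$.

\emph{Step 1: the weights.} By~\eqref{r0}, the map $s_0\mapsto s$ is bi-Lipschitz with constant $C'$, and it is odd up to an error $C'$. For $|s_0|\le2N^{1/2}$ one has $\la\approx1/N$. There the map is close to the identity and $e^{B(1-\tau^{1/3})}\le2$. The logarithmic derivatives of $\la,\tau,\phi_0,V^\circ$ with respect to $s_0$ are $O((1+|s_0|)^{-1}+\nu)$, and that of the exponential factor is $O(Bd/N)$. Hence, for $|s_0|\ge S/2$ and small $\iota$, all these logarithmic derivatives are $o(1)\ep^\circ$, and
\begin{equation}\label{small}
\phi\le o(1)\frac\psi\tau+\nu^{10}e^{-\nu\min(|s_0|,n)},\qquad|V^\circ_s|\le C'V^\circ\frac{|\la'|}{\la\tau}\le o(1)\ep^\circ V^\circ\phi .
\end{equation}
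It follows that the weights satisfy the requirements of $\Hy$ with a constant depending only on $C_2$.

\emph{Step 2: the region $|s_0|\le4S$.} Here $\la\approx1/N$. By~\eqref{bsys} and Lemmas~\ref{L.red} and~\ref{L.en}, the functions $\ell$, $g$, $q/\la$, $a/\la^2$ and $V/\la^2$ change by $O(C''/N)$, and $E/\la^2$ increases by at most that amount. This improves $\Hy(M')$ in this region. At $t=0$, \eqref{Volt} gives $V/V^\circ=1+O(e^{-cS}+N^{-1/2})$ at $s_0=S$, for some $c>0$. Moreover, $\ep$ is bounded below by a positive constant in this region, except on an interval of length $O(1)$. Using~\eqref{rVt0}, we conclude that
\begin{equation}\label{bdry}
|V-V^\circ|\le\phi V^\circ,\qquad|D_tV|\le C'\la V^\circ\qquad\text{at }s_0=S .
\end{equation}

\emph{Step 3: the pressure for $s_0\ge S$.} By~\eqref{rV}, \eqref{boot2} and~\eqref{small},
\[
|(\pa_s+\ep)(V-V^\circ)|\le\ep^\circ V^\circ\phi\,(4+o(1)+C'\tau^{1/3}).
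\]
By Step 1, $\pa_s+\ep$ acts on the weights as multiplication by $(1+o(1))\ep^\circ$. So comparison, starting from~\eqref{bdry}, gives
\begin{equation}\label{V1}
|V-V^\circ|\le V^\circ\phi\,(5+C'\tau^{1/3}),\qquad|V_s|\le C'\fb^2\phi .
\end{equation}
In particular $a=(1+o(1))\mu^\circ\tan(\pi\mu^\circ)(b^\circ)^2\approx\fa$, where $\mu^\circ:=(1-\ep^\circ)/2$. Together with~\eqref{boot2} and~\eqref{der}, this improves the bounds on $a,g,q,\mu$ in $\Hy(M')$.

By Lemma~\ref{L.ODE}, $\frac{4b^\circ}{\pi\ep^\circ}=\la(\frac2{3\tau}+O(\tau^{-1/3}))$. So the right side of~\eqref{rVt} is at most $\ep^\circ V^\circ\la(\frac{4+o(1)}{3\tau}+C'\tau^{-2/3})$. The same comparison gives $D_tV\le\la V^\circ(\frac3{2\tau}+C'\tau^{-2/3})$. With~\eqref{r0} we obtain $\gamma\le\la(2/\tau+C'\tau^{-2/3})$ for $s_0\ge2S$.

\emph{Step 4: closing the bootstrap.} From~\eqref{re}, \eqref{rb}, \eqref{V1} and Lemma~\ref{L.en} we get
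\begin{align*}
D_t|\beta-\beta^\circ|&\le\la\big(\tfrac5{3\tau}+C'\tau^{-2/3}\big)\phi b^\circ,\\
D_t|\ep-\ep^\circ|&\le\la\big(\tfrac1{3\tau}+C'\tau^{-2/3}\big)2\phi\ep^\circ,\\
D_tE&\le\la\big(\tfrac2{\tau}+C'\tau^{-2/3}\big)\la^2\phi^2,
\end{align*}
the last one for $s_0\ge2S$. On the other hand, the logarithmic time derivatives of $\phi b^\circ$, $\phi\ep^\circ$ and $\la^2\phi^2$ are at least
\[
\la\big(p/\tau+(B/3-C')\tau^{-2/3}\big),\qquad\text{with }p=2,\ 1,\ \tfrac{10}3\text{ respectively.}
\]
For $B$ large, the three bounds therefore improve by a factor $\frac9{10}$. The solution thus reaches time $t_0$.

We need one more estimate. Since $\Im c(\ep)=O(\tau^{2/3})$, the imaginary part of~\eqref{rb} gives $|D_t\Im(\beta-\beta^\circ)|\le C'\la\tau^{-2/3}\phi b^\circ$. Hence
\begin{equation}\label{imag}
|\Im(\beta-\beta^\circ)|\le C''\phi .
\end{equation}

\emph{Step 5: the arc-chord condition.} For $s_0\ge S/2$, \eqref{der} and~\eqref{osc} give $\Im g=o(1)$ and $\check\ell-\ell=i\pi\mu+o(1)$. So the two ends of the curve are graphs over $|z|$, nearly radial, and separated at equal radii by an angle in $[c,2]$. The part $|s_0|\le4S$ is $C^1$ close to its initial position. Points with $|s_0|\ge4S$ are less than half as far from the origin as points with $|s_0|\le S$. This bounds the arc-chord constant independently of $\nu$.

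\emph{Step 6: the state at time $t_0$.} Implicit constants may now depend on $N$, but not on $\nu$. We have $\ep_0\approx\nu$, and~\eqref{orb} follows from Lemma~\ref{L.ODE}. In the notation of Proposition~\ref{P.final},
\[
\la\approx1,\qquad\psi\approx m^{-3/2}e^{-\nu|s_0|},\qquad\tau\approx L^{-3/2}.
\]
So the two definitions of $\fa$ and $\fb$ are equivalent. For $M$ large we have $e^{-\nu|s_0|/2}\ls\om^2$. Then $\psi/\tau\ls(1+y)^{-3/2}\om^2$, and the last term in the bound~\eqref{small} for $\phi$ is $O(m^{-2}\om^2)$. Hence $\vp\ls m^{-1/2}\om^2$, which gives $\Hy(M)$.

For $s\ge M$ the number $\tau$ is small. Integrating the asymptotics of Lemma~\ref{L.ODE} over $[\la t_0,t_0]$, we find
\[
\Re\beta^\circ\le\Re\beta_*(t_0)-c\,b^\circ\frac\psi\tau,\qquad\ep^\circ\ge\ep_0+c\,\ep^\circ\frac\psi\tau,
\]
where $c>0$ depends only on the orbit. These gains dominate the term $o(1)\psi/\tau$ in~\eqref{small}. This proves the one-sided bounds for $\Re\De\beta$ and $\De\ep$ in~\eqref{init}. The same integration gives
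\[
|\beta^\circ-\beta_*|\ls b\,\psi/\tau,\qquad|\ep^\circ-\ep_0|\ls\psi^{2/3},\qquad|\Im(\beta^\circ-\beta_*)|\ls\psi,\qquad\Re\beta^\circ\gtrsim\fb .
\]
The rest of~\eqref{init} follows from these bounds, \eqref{boot2}, \eqref{imag} and $bm^{-1/2}\approx y^{-1/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{T.precise}}

In case (i), we apply Proposition~\ref{P.first} with $\nu$ so small that Proposition~\ref{P.final} applies at $t_0$.

In case (ii), Proposition~\ref{P.final} applies at $t_0=0$ with a larger $M$. Indeed, $K\approx\ep_0$, so $\fb\approx1$ and $\fa\approx L$. The deviations $\De\ep$, $\De\beta$ and $W-b^2/\pi$ are $O(e^{-\nu s})$. Thus~\eqref{Volt} and Lemma~\ref{L.Q} give $a\ls L$ everywhere and $a\approx L$ for large $s$. For bounded $s$ we have $a\gtrsim1$ by~\eqref{A}, because $|F|\approx e^{-\mu_*|s|}$ for large $|s|$. Lastly, $E\ls Le^{-2\nu|s|}$.

In both cases we have solutions of~\eqref{sys} on $[0,T)$ with bounds independent of $\ka$. On compact sets of $s$, these bounds control the solutions and their time derivatives up to $t=T$. A subsequence converges locally uniformly as $\ka\to0$. The nonlocal terms converge by dominated convergence in~\eqref{A} and in the Poisson formula. The limit solves~\eqref{sys} with $\ka=0$, obeys the same bounds and extends to $t=T$.

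Let $z(\si,t)$ be a Lagrangian parametrization of the interface. Then $|\pa_tz_\si|=|q+q_s/g||z_\si|\ls b|z_\si|$ for $t\ge t_0$, and $\int_{t_0}^Tb\,dt\ls\ep_0$. So for small $\ep_0$ the arc-chord constant at most doubles after $t_0$, and we have a solution of~\eqref{WW}. Furthermore, $z_\si(\cdot,t)/|z_\si(\cdot,t_0)|$ converges uniformly as $t\to T$. The limit curve therefore has a corner of angle $\lim\Th(t)=\frac\pi2$. This proves~(a).

For large $|\Re w|$ we have $|\log|Z||\approx|\Re w|$. By~\eqref{osc} and the Poisson formula, $d\bar v/dz=q+q_w/g$ has modulus $|\beta|+O(\fb\vp)\approx\fb$. Also $-\pa_nP=a|Z|/|g|\approx\fa|Z|$. As $\ep_*\approx(T-t)^{2/3}$, this proves~(b).

For (c) we use~\cite[Theorem 4.1]{CEG} with weight exponent $\frac12$ and order $2$. It gives uniqueness among solutions with an acute corner, a finite arc-chord constant, $-\pa_nP\gtrsim|z-z_*|$, and the following regularity in the logarithm of the Lagrangian distance to the corner. After subtracting their limits at the corner, the tangent angle, $\log|z_\si|$ and $(\bar v-b_1z)/|z|$ must be continuous in time with values in $H^3$, $H^{5/2}$ and $H^{7/2}$, and $C^1$ in time with one derivative fewer. For our solution these functions are
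\[
\vt+\arg g,\qquad\log|z_\si(\cdot,0)|+\int_0^t\Re(\eta+\eta_s/g)\,dt',\qquad(q-b_1)e^{i\vt},
\]
composed with the flow of $U$. On each interval $[0,T_1]$ with $T_1<T$, they and their time derivatives converge exponentially at the corner in $H^4_{\rm loc}$, because $k\ge5$. So our solution belongs to that class. It cannot be continued there beyond $T$, since $|b_1|\to\infty$. \qed

\section{Corners that are not acute}\label{S.obtuse}

\begin{proof}[Proof of Theorem~\ref{T.3}]
Suppose that there is such a solution. Let $X(z,t)$ be its flow and $\Phi$ its potential. Write $X_*:=X(z_*,t)$, $v_*:=v(X_*,t)$ and $G:=\nabla X(z_*,t)=I+O(t)$. Since $-\De P=|\nabla v|^2$, we have $P\ge0$. Bernoulli's law, which extends to the boundary by continuity, gives
\begin{equation}\label{Bern}
\big[\Phi(X)-\Phi(X_*)\big]_0^t=\int_0^t\Big(\tfrac12|v(X)|^2-\tfrac12|v_*|^2-P(X)\Big)dt'.
\end{equation}
Divide by $r:=|z-z_*|$ and let $z\to z_*$ along each of the two arcs. The two tangents are linearly independent, so $[G^{\top}v_*]_0^t=\int_0^t\dot G^{\top}v_*\,dt'$. Hence $v_*$ is constant, and we may assume that it is zero. Then~\eqref{Bern} shows that $\int_0^tP(X)\,dt'=O(r^2)$ for all $z$ near $z_*$.

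For small $t>0$ the corner has opening at least $\frac\pi2-Ct$. So $\Om(t)$ contains a truncated sector of opening $\Th':=\frac\pi2-2Ct$ about the bisector. In this sector $|\nabla v|^2\ge c>0$, with $c$ independent of $t$. In polar coordinates $(\varrho,\varphi)$ adapted to it, the maximum principle gives
\[
P\ge\frac c4\varrho^2\Big(\frac{\cos2\varphi}{\cos\Th'}-1\Big)-C_t\,\varrho^{\pi/\Th'}\cos\frac{\pi\varphi}{\Th'} .
\]
Let $z\to z_*$ along the initial bisector. As $\pi/\Th'>2$, we get $\liminf P(X)/r^2\gtrsim1/t$. By Fatou's lemma, this contradicts the bound on the time integral of $P(X)$.
\end{proof}

\appendix
\section{The ODE system}

\begin{lemma}\label{L.ODE}
Consider solutions of~\eqref{ODE} with $0<\Th<\frac\pi2$ and $\beta_*\neq0$.
\begin{enumerate}
\item[i)] The quantities $K=b^2\cot\Th$ and $\Im\beta_*/\sin\Th$ are conserved.
\item[ii)] The data that blow up form an open set. It contains all data with $\beta_*$ real and positive. It also contains the invariant region $\{\Th>\frac\pi4,\ \Re\beta_*>0\}$, in which $\Re\beta_*$ increases.
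\item[iii)] Along a blowup orbit, with $\tau:=T-t$, one has $\ep_*\approx\tau^{2/3}$ and $b\approx\tau^{-1/3}$. Each of
\[
\frac{4b}{\pi\ep_*},\qquad-\frac{\dot\ep_*}{\ep_*},\qquad\frac{2\dot b}b
\]
equals $\frac2{3\tau}+O(\tau^{-1/3})$. For small $\tau$, one also has $\Re\beta_*\approx b$, $\Re\dot\beta_*\approx\tau^{-4/3}$ and $|\Im\dot\beta_*|\ls1$. The constants are locally uniform in the data.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\beta_*=x_1+ix_2$. Then
\[
\dot x_1=\frac{x_1^2-x_2^2\cos2\Th}{\cos\Th},\qquad\dot x_2=2x_1x_2\cos\Th,\qquad\dot b=\frac{bx_1}{\cos\Th},
\]
and (i) follows. For real data, and in the region of (ii), we have $\dot x_1\ge x_1^2$, so these orbits blow up. Conversely, by (i) the angle cannot reach $0$ in finite time, and on a blowup orbit $\Th\to\frac\pi2$ with $x_2$ bounded. Such an orbit must enter the region of (ii), which proves openness.

Near $T$ we have $b^2=K\cot(\pi\ep_*/2)$ and $x_1=b(1+O(\ep_*))$. Hence $\dot\ep_*=-\frac4\pi b\,(1+O(\ep_*))$, and $\frac d{dt}\ep_*^{3/2}$ is a negative constant times $1+O(\ep_*)$. Integrating back from $T$ gives (iii).
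\end{proof}

\end{document}
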